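\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools,enumitem,hyperref}

\title{Sharp bounds on the number of Ruelle resonances for Gevrey hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\n}[1]{\left\| #1 \right\|}
\newcommand{\st}{\textup{st}}
\newcommand{\un}{\textup{un}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

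\maketitle

\begin{abstract}
J\'ez\'equel proved that an $s$-Gevrey Anosov flow in dimension $n$ has $\mathcal{O}(r^{1+(n-1)s})$ Ruelle resonances of modulus at most $r$. For $s>1$, we lower this exponent for every flow that preserves no smooth volume. Every flow that does preserve one has arbitrarily small time changes for which the bound is attained up to a constant. In dimension three, we find the optimal exponent in all cases.
\end{abstract}

\section{Introduction}

Let $\phi=(\phi_t)_{t\in\R}$ be a $C^\infty$ Anosov flow on a compact connected manifold $M$ of dimension $n$. The Laplace transforms of its correlation functions continue meromorphically to $\CC$, with poles in a discrete set whose elements are called \emph{Ruelle resonances} \cite{BL,FS}. The resonances are also the zeros of an entire function \cite{GLP,DZ}, the \emph{dynamical determinant}, given for $\re z\gg1$ by
\begin{equation*}
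d(z)=\exp\Big(-\sum_{\gamma}\frac{T_\gamma^\#}{T_\gamma}\frac{e^{-zT_\gamma}}{|\det(I-\mathcal{P}_\gamma)|}\Big).
\end{equation*}
The sum runs over the periodic orbits, and $T_\gamma$, $T_\gamma^\#$, $\mathcal{P}_\gamma$ are the length, the primitive length and the linearized Poincar\'e map of $\gamma$. This paper is about the number $N(r)$ of resonances of modulus at most $r$, counted with multiplicity, as $r\to+\infty$.

The known upper bounds on $N(r)$ depend on the regularity of $\phi$. For real-analytic flows, the work of Rugh and Fried \cite{Rugh,Fried} gives $N(r)=\mathcal{O}(r^n)$. For $s$-Gevrey flows, Guedes Bonthonneau and J\'ez\'equel \cite{GBJ} obtained $N(r)=\mathcal{O}(r^{ns})$, and J\'ez\'equel \cite{J26} recently improved this to
\begin{equation}\label{eq:known}
N(r)=\mathcal{O}(r^{1+(n-1)s}).
\end{equation}
Lower bounds have mostly been obtained in vertical strips, see \cite{JT} for general flows and \cite{FT} for contact flows. They do not decide whether \eqref{eq:known} is sharp. Our first result shows that the answer depends on the existence of an invariant volume.\footnote{A smooth volume is a measure with smooth positive density. Gevrey regularity and small time changes are defined in \S\ref{subsection:gevrey}. We write $f\asymp g$ when $C^{-1}g\le f\le Cg$ for some $C>0$ and all large $r$ (or all small $\epsilon$).}

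\begin{theorem}\label{theorem:dichotomy}
Let $s>1$ and let $\phi$ be an $s$-Gevrey Anosov flow on a compact connected manifold of dimension $n$.
\begin{enumerate}[label=(\roman*)]
\item If $\phi$ preserves no smooth volume, then $N(r)=\mathcal{O}(r^{1+(n-1)s-\eta})$ for some $\eta>0$.
\item If $\phi$ preserves a smooth volume, then it has arbitrarily small $s$-Gevrey time changes for which $N(r)\asymp r^{1+(n-1)s}$.
\end{enumerate}
\end{theorem}

In dimension three, we can also identify the exponent in case (i). An ergodic measure $\mu$ then has an entropy $h_\mu$ and two non-zero Lyapunov exponents $\lambda_\un(\mu)>0>-\lambda_\st(\mu)$. We set
\begin{equation}\label{eq:D}
D=\sup_{\mu\textup{ ergodic}}h_\mu\Big(\frac{1}{\lambda_\un(\mu)}+\frac{1}{\lambda_\st(\mu)}\Big).
\end{equation}
This number is unaffected by time changes.

\begin{theorem}\label{theorem:three}
Let $s>1$ and let $\phi$ be an $s$-Gevrey Anosov flow on a compact connected manifold of dimension $3$. Then
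\begin{equation*}
N(r)\le r^{3+(s-1)D+o(1)},
\end{equation*}
and there are arbitrarily small $s$-Gevrey time changes of $\phi$ for which equality holds.
\end{theorem}

By Young's formula \cite{Young,BW}, $1+D$ is the supremum of the dimensions of the ergodic measures. We have $D\le2$, with equality exactly when $\phi$ preserves a smooth volume (compare \cite{MM}). The bound \eqref{eq:known} corresponds to $D=2$.

\begin{remark}
Both theorems follow from estimates that hold for every basic set $K$ and every lift of the flow to a vector bundle (Theorems \ref{theorem:upper}, \ref{theorem:lower} and \ref{theorem:capacities}). These also give the fractal bound
\begin{equation*}
N(r)\le r^{n+(s-1)(\overline{\dim}_BK-1)+o(1)},
\end{equation*}
where $\overline{\dim}_B$ is the upper box dimension. All our bounds on $N(r)$ hold for $\log\max_{|z|\le r}|d(z)|$ as well. In particular $|d(z)|\le C\exp(C|z|^{1+(n-1)s})$ in all cases. This removes the logarithmic factor that appears in \cite[Theorems 2 and 4]{J26} when $1+(n-1)s$ is an integer.
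\end{remark}

\begin{remark}
We obtain the optimal exponent for volume-preserving Anosov flows, for conformal basic sets, and for basic sets carrying an Ahlfors regular invariant measure. For other basic sets, our upper and lower bounds involve two different averages of the mass that invariant measures give to small balls. We do not know whether they always lead to the same exponent.
\end{remark}

\subsection*{Strategy of proof}

As in \cite{Rugh,Fried,J26}, we replace the flow by the hyperbolic maps that it induces between transverse disks. From \cite{J26} and \cite[Appendix B]{J22} we take the use of localized Fourier series and of an escape function of order $1/s$. A smooth cutoff on the disks replaces the Markov partition of \cite{J26}, so that $d(z)$ is a single Fredholm determinant instead of a quotient.

For $|z|\le r$ the transfer operator has size $e^{\mathcal{O}(r)}$. This is also the Gevrey norm of a suitable cutoff at the scale $\epsilon=r^{1-s}$. We may therefore cut the disks into cells of size $\epsilon$ at no cost, and each cell carries about $r^{n-1}$ relevant Fourier modes. Covers that depend on the spectral parameter are familiar from fractal Weyl bounds \cite{Sjostrand,GLZ}. The further observation here is that a principal minor of the resulting matrix vanishes unless its cells can be arranged into periodic pseudo-orbits. What limits the growth of $d$ is thus the number of cells over which an \emph{invariant measure} can spread evenly. For a dissipative flow this is much smaller than the total number of cells.

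For the lower bound, we turn an evenly spread invariant measure into a long family of periodic orbits that is isolated at the scale $\epsilon$. A Gevrey weight can then suppress all other periodic orbits, and the weighted determinant becomes an explicit product with many zeros. Subharmonicity in a parameter transfers the growth of this product to a small random time change. Deducing generic lower bounds from one complex example is an idea of Christiansen \cite{Christiansen}. It was brought to hyperbolic dynamics by Bandtlow and Naud \cite{BN}, and applied to Gevrey weights in \cite[Appendix B]{J22}. We apply it to a single Taylor coefficient of the determinant at each scale, which loses only constants.

\subsection*{Structure of the paper}

In \S\ref{section:preliminaries}, we collect background material and state the general results. In \S\ref{section:single}, we count the zeros contributed by one periodic orbit.

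In \S\ref{section:sections}, we introduce transverse sections, construct the isolated families of periodic orbits, and reduce the upper bound to Lemma \ref{lemma:main}. That lemma is proved in \S\ref{section:determinants}.

The lower bound is proved in \S\ref{section:lower}. In \S\ref{section:capacities}, we estimate the quantities that enter both bounds. Appendix \ref{appendix} contains two lemmas on entire functions.

\section{Preliminaries}\label{section:preliminaries}

Throughout, $s>1$, $n\ge2$ and $m=n-1$. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the large parameter $r$ or on the small parameter $\epsilon$.

\subsection{Basic sets and dynamical determinant}

Let $\phi$ be a smooth flow with generator $X$ on a compact Riemannian manifold $M$ of dimension $n$. Let $K$ be a \emph{basic set}: a compact, invariant, locally maximal, transitive hyperbolic set without fixed points, in which periodic orbits are dense. We write $T_KM=E_\un\oplus E_\st\oplus\R X$ for the hyperbolic splitting. Let $\Phi$ be a fibrewise linear lift of $\phi$ to a complex vector bundle $E$ of positive rank. For $\re z\gg1$, set
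\begin{equation}\label{eq:determinant}
d(z)=\exp\Big(-\sum_{\gamma\in\mathfrak{P}}\frac{T_\gamma^\#}{T_\gamma}\frac{\tr(\Phi_\gamma)}{|\det(I-\mathcal{P}_\gamma)|}e^{-zT_\gamma}\Big).
\end{equation}
Here $\mathfrak{P}$ is the set of periodic orbits in $K$, primitive or not, and $\Phi_\gamma$ is the action of $\Phi_{T_\gamma}$ on the fibre over a point of $\gamma$. The function $d$ extends to an entire function (see \cite{DG}, or Lemma \ref{lemma:main} in the Gevrey case), and the resonances are its zeros.

If $f$ is entire, we let $N_f(r)$ be its number of zeros in $\set{|z|\le r}$ and $\cT_f(r)=\log\max_{|z|\le r}|f(z)|$. We omit the index when $f=d$.

We use two standard forms of the closing lemma: Lipschitz shadowing of periodic pseudo-orbits, and closing with a bounded gap. See \cite{Bowen}, \cite[Chapter 5]{FH} and \cite[\S1.5]{Pilyugin}.

\begin{proposition}\label{proposition:closing}
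\begin{enumerate}[label=(\roman*)]
\item For every $t_0>0$ there are $C,\delta_0>0$ with the following property. Let $\sigma$ be a permutation of a finite set $I$. Let $x_i\in K$ and $\tau_i\ge t_0$ satisfy $\dist(\phi_{\tau_i}x_i,x_{\sigma i})\le\delta\le\delta_0$ for $i\in I$. Then there are $y_i\in K$ and increasing $2$-bi-Lipschitz bijections $h_i:[0,\tau_i]\to[0,\tau_i']$ such that
\begin{equation*}
\phi_{\tau_i'}y_i=y_{\sigma i}\quad\textup{and}\quad\dist(\phi_{h_i(t)}y_i,\phi_tx_i)\le C\delta\ \textup{ for }t\in[0,\tau_i].
\end{equation*}
\item For every $\delta>0$ there is $L>0$ with the following property. For $x\in K$ and $T>0$, there is a point $y\in K$ with a period in $[T,T+L]$ such that $\dist(\phi_tx,\phi_ty)\le\delta$ for $t\in[0,T]$.
\end{enumerate}
\end{proposition}

No upper bound on the $\tau_i$ is needed in (i), since long arcs may be subdivided. Gluing the intervals $[0,\tau_i']$ according to $\sigma$ gives a finite union of circles $\mathbb{T}$ and a map $\gamma:\mathbb{T}\to K$ that follows the flow. We call $\gamma$ the \emph{closing} of the arcs $\phi_{[0,\tau_i]}x_i$.

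Let $\mathcal{M}$ be the set of invariant probability measures on $K$. For a continuous function $f$ on $K$, we write $S_a^bf(x)=\int_a^bf(\phi_tx)\mathrm{d}t$. The pressure of $f$ is $P(f)=\sup_{\mu\in\mathcal{M}}(h_\mu+\int f\mathrm{d}\mu)$, and the supremum may be restricted to ergodic measures. Bowen balls are denoted by
\begin{equation*}
B_\delta(x;t_-,t_+)=\set{y\in M:\dist(\phi_tx,\phi_ty)\le\delta\textup{ for }t\in[t_-,t_+]}.
\end{equation*}
A set $Z\subseteq K$ is \emph{$\delta$-separated on $[t_-,t_+]$} if none of its points lies in the Bowen ball of another. For such a set and every $\eta>0$, the variational principle gives
\begin{equation}\label{eq:pressure}
\sum_{x\in Z}\exp(S_{t_-}^{t_+}f(x))\le C_{f,\delta,\eta}\,e^{(P(f)+\eta)(t_+-t_-)}.
\end{equation}

Let $J^\un,J^\st$ be H\"older functions on $K$ such that
\begin{equation*}
|\det D\phi_t|_{E_\un}|\asymp\exp(S_0^tJ^\un)\quad\textup{and}\quad|\det D\phi_t|_{E_\st}|\asymp\exp(-S_0^tJ^\st),
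\end{equation*}
uniformly on $K$ and in $t$. After averaging along the flow, we may assume that each of them is positive unless the corresponding bundle is zero.

\begin{proposition}[{\cite[\S\S4--5]{BR}}]\label{proposition:BR}
For small $\delta>0$, $x\in K$ and $T\ge0$, the volume of $B_\delta(x;0,T)$ is at most $C_\delta\exp(-S_0^TJ^\un(x))$. Moreover $P(-J^\un)\le0$, with equality if and only if $K$ is an attractor.
\end{proposition}

We call $K$ \emph{conformal} if $E_\un$ and $E_\st$ are non-zero and $|D\phi_tv|\le C|D\phi_tv'|$ for all $t\in\R$ and all unit vectors $v,v'$ in the same fibre of $E_\un$, or of $E_\st$. This is automatic when both bundles have rank one. For conformal $K$, we define $D$ by \eqref{eq:D}, using the ergodic measures on $K$.

\subsection{Gevrey regularity}\label{subsection:gevrey}

For a smooth function $f$ on an open subset of a Euclidean space and $R>0$, let
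\begin{equation*}
\n{f}_R=\sum_\alpha\frac{\sup|\partial^\alpha f|}{R^{|\alpha|}\alpha!^s}.
\end{equation*}
This is a Banach algebra norm by Leibniz' formula. A function is $s$-Gevrey, or $G^s$, if locally one of these norms is finite. The class $G^s$ has partitions of unity, and it is stable under composition, implicit functions and flows, see \cite[\S2.2]{J26}. In particular, if $F$ is $G^s$ near the closure of a bounded open set $U$, then $\n{f\circ F}_{R'}\le C\n{f}_R$ on $U$, where $R'$ and $C$ depend only on $F$, $U$ and $R$. From now on, $M$, $\phi$, $E$ and $\Phi$ are $G^s$.

A \emph{$G^s$ time change} of $\phi$ is the flow of $X/(1+V)$, where $V>-1$ is a $G^s$ function. The lift $\Phi$ is reparametrized in the same way. The set $K$ remains basic, the conjugacy classes of $\mathcal{P}_\gamma$ and $\Phi_\gamma$ are unchanged, and $T_\gamma$ becomes $T_\gamma+\int_\gamma V\mathrm{d}t$. We say that a property holds for \emph{arbitrarily small} time changes if it holds along a sequence $(V_k)$ such that $\n{V_k}_R\to0$, for a fixed $R$, in the charts of a finite atlas.

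The next lemma is a Gevrey version of the Ehrenpreis cutoffs, see \cite[\S1.4]{Hormander}.

\begin{lemma}\label{lemma:cutoff}
Let $c_0,R>0$. For every $r\ge1$ there is a function $\vartheta\ge0$ on $\R^m$, of integral $1$ and supported in $\set{|x|<c_0r^{1-s}}$, such that $\n{\mathbf{1}_A*\vartheta}_R\le e^{Cr}$ for every Borel set $A$. Here $C$ depends only on $c_0,R,m,s$.
\end{lemma}

\begin{proof}
Fix $s'\in(1,s)$ and a $G^{s'}$ probability density supported in the open unit ball. Rescale it to the ball of radius $c_0r^{1-s}/p$, where $p=\lceil r\rceil$, and let $\vartheta$ be the $p$-th convolution power of the result. For $|\alpha|=k$, distribute the derivatives so that each factor receives at most $\lceil k/p\rceil$ of them. This gives $\n{\partial^\alpha\vartheta}_{L^1}\le(Cr^s(1+k/r)^{s'})^k$. Since $\alpha!\ge(k/C)^k$, we find
\begin{equation*}
\n{\mathbf{1}_A*\vartheta}_R\le1+\sum_{k\ge1}\big(C(r/k)^s(1+k/r)^{s'}\big)^k.
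\end{equation*}
If $C'$ is large, the terms with $k\ge C'r$ are at most $2^{-k}$. Each of the others is at most $(Cr/k)^{sk}\le e^{sCr}$.
\end{proof}

We also need the usual Gevrey non-stationary phase estimate.

\begin{lemma}\label{lemma:phase}
Let $F$ be a $G^s$ map from a neighbourhood of a closed ball $\overline{U}\subseteq\R^m$ to $\R^m$, and let $R,\varpi>0$. There is $C$ with the following property. Let $\xi,\xi'\in\R^m$ and $\varrho=|\xi|+|\xi'|$. If $h$ has compact support in $U$ and $|DF^\top\xi'-\xi|>\varpi\varrho$ on $\supp h$, then
\begin{equation*}
\Big|\int h(x)e^{i(\xi'\cdot F(x)-\xi\cdot x)}\mathrm{d}x\Big|\le C\n{h}_R\exp(-\varrho^{1/s}/C).
\end{equation*}
\end{lemma}

\begin{proof}
Write the phase as $\varrho\varphi$, and let $Y=\nabla\varphi/|\nabla\varphi|^2$ on $U\cap\set{|\nabla\varphi|>\varpi}$. After increasing $R$, we have $\n{Y}_R\le C$ uniformly in $\xi,\xi'$. Let $k\ge1$ and $R'\in[R,eR]$. Since $j^se^{-j/k}\le Ck^s$ for all $j$, we have $\n{\operatorname{div}(fY)}_{R'e^{1/k}}\le Ck^s\n{f}_{R'}$. Thus $k$ integrations by parts bound the integral by $C(C_1k^s/\varrho)^k\n{h}_R$. For large $\varrho$, take $k=\lfloor(\varrho/eC_1)^{1/s}\rfloor$. For bounded $\varrho$ the estimate is trivial.
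\end{proof}

\subsection{Detailed results}

We measure how evenly an invariant measure can spread at the scale $\epsilon$ by the following \emph{capacities}. For $q\in(0,\infty)$, let
\begin{align*}
\cC_q(\epsilon)&=\epsilon\sup_{\mu\in\mathcal{M}}\Big(\int\mu(B(x,\epsilon))^q\mathrm{d}\mu(x)\Big)^{-1/q},\\
\cC_\infty(\epsilon)&=\epsilon\sup_{\mu\in\mathcal{M}}\Big(\sup_{x\in M}\mu(B(x,\epsilon))\Big)^{-1}.
\end{align*}
These integrals are the ones that define the generalized dimensions of a measure \cite{HP}, but here the measure may depend on the scale. The factor $\epsilon$ discounts the direction of the flow. A time change replaces $\mu$ by a multiple of $(1+V)\mu$, so it changes the capacities by bounded factors only.

In the three theorems below, $K$ is any basic set of a $G^s$ flow in dimension $n$, and $\Phi$ is any $G^s$ lift.

\begin{theorem}\label{theorem:upper}
Let $q=1/((n-1)s)$. There is $C>0$ such that, for all large $r$,
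\begin{equation*}
\max(N(r),\cT(r))\le Cr^n\cC_q(r^{1-s}).
\end{equation*}
\end{theorem}

\begin{theorem}\label{theorem:lower}
There are arbitrarily small $G^s$ time changes of $\phi$ such that, for some $c>0$ and all large $r$,
\begin{equation*}
\cT(r)\ge cr^n\cC_\infty(r^{1-s})\quad\textup{and}\quad N(r)\ge r^{n-o(1)}\cC_\infty(r^{1-s}).
\end{equation*}
If $\cC_q\asymp\cC_\infty$ for $q=1/((n-1)s)$, then these time changes satisfy $N(r)\asymp\cT(r)\asymp r^n\cC_\infty(r^{1-s})$.
\end{theorem}

\begin{theorem}\label{theorem:capacities}
For $q\in(0,\infty]$, the following holds as $\epsilon\to0$.
\begin{enumerate}[label=(\roman*)]
\item We have $c\le\cC_\infty(\epsilon)\le\cC_q(\epsilon)\le\epsilon\Cov(\epsilon)\le C\epsilon^{1-n}$, where $\Cov(\epsilon)$ is the least number of sets of diameter less than $\epsilon$ that cover $K$.
\item If some $\mu\in\mathcal{M}$ satisfies $\mu(B(x,\epsilon))\asymp\epsilon^{1+\alpha}$ uniformly in $x\in K$, then $\cC_q(\epsilon)\asymp\epsilon^{-\alpha}$.
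\item Let $P_0=P(-(J^\un+J^\st)/2)$, and let $\Lambda>0$ be such that $\n{D\phi_t}\le Ce^{\Lambda|t|}$ on $K$ for all $t\in\R$. Then $P_0\le0$ and
\begin{equation*}
\cC_q(\epsilon)\le\epsilon^{1-n+2|P_0|/\Lambda-o(1)}.
\end{equation*}
Moreover $P_0<0$, unless $K$ is a connected component of $M$ on which $\phi$ preserves a smooth volume.
\item If $K$ is conformal, then $\cC_q(\epsilon)=\epsilon^{-D+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{theorem:dichotomy} and \ref{theorem:three}]
The nonwandering set of an Anosov flow is a finite disjoint union of basic sets. The determinant of the flow is the product of their determinants, so the counting functions add up.

If there is no invariant smooth volume, then $P_0<0$ for each basic set. Theorems \ref{theorem:upper} and \ref{theorem:capacities}(iii) give Theorem \ref{theorem:dichotomy}(i), with any $\eta$ smaller than all the numbers $2(s-1)|P_0|/\Lambda$. If there is an invariant smooth volume, then $M$ is a basic set and Theorem \ref{theorem:capacities}(ii) applies with $\alpha=n-1$. Since $n+(s-1)(n-1)=1+(n-1)s$, Theorem \ref{theorem:lower} gives Theorem \ref{theorem:dichotomy}(ii).

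When $n=3$, all the basic sets are conformal. Theorem \ref{theorem:three} follows from Theorem \ref{theorem:capacities}(iv), by applying Theorem \ref{theorem:upper} to each basic set and Theorem \ref{theorem:lower} to one for which $D$ is largest.
\end{proof}

\section{Contribution of a single periodic orbit}\label{section:single}

For a primitive orbit $\gamma\in\mathfrak{P}$ and $T>0$, let
\begin{equation*}
d_{\gamma,T}(z)=\exp\Big(-\sum_{p\ge1}\frac1p\frac{\tr(\Phi_\gamma^p)}{|\det(I-\mathcal{P}_\gamma^p)|}e^{-zpT}\Big).
\end{equation*}
This function is computed in \cite[\S3]{J26}. We need a lower bound on its number of zeros that is uniform in $\gamma$.

\begin{lemma}\label{lemma:single}
The function $d_{\gamma,T}$ is entire. There is $C>0$, independent of $\gamma$, such that if $T\in[T_\gamma/2,2T_\gamma]$ and $r\ge C$, then $d_{\gamma,T}$ has at least $r^nT_\gamma/C$ zeros of modulus at most $r$.
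\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_m$ be the eigenvalues of $\mathcal{P}_\gamma$. Expanding $|\det(I-\mathcal{P}_\gamma^p)|^{-1}$ in geometric series gives $d_{\gamma,T}(z)=\prod_\rho(1-\rho e^{-zT})$, where $\rho$ runs over the summable family
\begin{equation*}
\rho=\pm\zeta\prod_{|\nu_i|>1}\nu_i^{-1-\alpha_i}\prod_{|\nu_i|<1}\nu_i^{\alpha_i},\qquad\alpha\in\mathbb{N}^m,\quad\zeta\textup{ an eigenvalue of }\Phi_\gamma.
\end{equation*}
The sign is that of $\prod_{|\nu_i|>1}\nu_i$. The product is entire, and its zeros are the numbers $(\log\rho+2i\pi k)/T$ with $k\in\mathbb{Z}$.

The moduli of $\zeta$ and of the $\nu_i$ lie between $e^{-CT_\gamma}$ and $e^{CT_\gamma}$. Hence $|\log|\rho||\le rT/2$ for at least $cr^m$ values of $\alpha$. Since $T_\gamma$ is bounded from below, each of them gives at least $crT$ zeros in the disk.
\end{proof}

\section{Transverse sections}\label{section:sections}

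We fix a section in \S\ref{subsection:section}. In \S\ref{subsection:isolated} we construct the periodic orbits needed for the lower bound. In \S\ref{subsection:counting} we express $d(z)$ through a transfer operator on the section.

\subsection{Choice of a section}\label{subsection:section}

\begin{lemma}
There are a finite union $\Sigma$ of open $G^s$ disks of dimension $m$, a compact set $\Sigma_0\subseteq\Sigma$ and $T_0>0$ with the following properties. The disks have disjoint closures, and each is relatively compact in a larger $G^s$ disk transverse to $X$. Every open orbit arc of length $T_0$ in $K$ meets $\Sigma_0$.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many $G^s$ flow boxes $U\times(-a,a)$, each relatively compact in a larger one, and treat them in turn. For $x\in\overline{U}$, the segment $\set{x}\times[-a,a]$ meets the closures of the disks already chosen in a finite set. So there are a small ball $U_x$ centred at $x$ and an open interval $I_x\subseteq(-a,a)$ such that $\overline{U}_x\times I_x$ avoids these closures. Cover $\overline{U}$ by finitely many of the concentric balls $\frac12U_x$, and add the corresponding disks $U_x\times\set{t_x}$, with distinct heights $t_x\in I_x$. Let $\Sigma_0$ be the union of the closed disks of half radius.
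\end{proof}

We identify $\Sigma$ with a union of balls in $\R^m$ with disjoint closures. The Euclidean distance on $\Sigma$ is equivalent to the Riemannian one. Fix a compactly supported $G^s$ function $\chi:\Sigma\to[0,1]$ equal to $1$ on $\Sigma_0$, and let $\Sigma_1=\supp\chi$. Fix $t_0>0$ such that $(x,t)\mapsto\phi_tx$ embeds $\overline{\Sigma}\times[-t_0,t_0]$ in $M$. A \emph{crossing} of an orbit is a time at which it lies in $\Sigma$. Distinct crossings are more than $t_0$ apart.

If $x$ and $\phi_tx$ lie in $\Sigma$, there is a $G^s$ function $\tau$ near $x$ such that $\tau(x)=t$ and $F(y)=\phi_{\tau(y)}y\in\Sigma$. We call $F$ a \emph{holonomy}. When $x,\phi_tx\in\Sigma_1$, the size of its domain and its $C^2$ norm are controlled by an upper bound on $|t|$. Suppose that $x\in K\cap\Sigma$ and that $F_+,F_-$ are holonomies at $x$ whose times are respectively at least $t$ and at most $-t$, where $t\ge0$. Hyperbolicity then gives
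\begin{equation}\label{eq:hyperbolic}
|v|\le Ce^{-ct}\big(|DF_+(x)v|+|DF_-(x)v|\big)\quad\textup{for }v\in\R^m.
\end{equation}
We record two elementary facts, valid for fixed $L$ and small $\epsilon$. They hold because $X$ is transverse to $\overline{\Sigma}$ and does not vanish on $K$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The set of points of $\Sigma$ within $L\epsilon$ of a given orbit arc of length at most $L$ meets at most $C_L$ cubes of the grid of mesh $\epsilon$.
\item\label{F2} An orbit arc in $K$ of length at most $L$ spends a time at most $C_L\epsilon$ in any ball of radius $\epsilon$.
\end{enumerate}

\subsection{Isolated families of periodic orbits}\label{subsection:isolated}

If $\Gamma$ is a finite union of periodic orbits, we write $|\Gamma|$ for the sum of their primitive lengths.

\begin{proposition}\label{proposition:isolated}
There is $c>0$ such that for every small $\epsilon$ there is a finite union $\Gamma\subseteq K$ of periodic orbits with the following properties. First, $|\Gamma|\ge c\,\cC_\infty(\epsilon)$. Second, every periodic orbit in $K$ that is not contained in $\Gamma$ meets $\Sigma_0$ at a point at distance at least $c\epsilon$ from $\Gamma\cap\Sigma$.
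\end{proposition}

The proof uses the following rounding lemma twice. It is a variant of Lax's approximation of measure-preserving maps by permutations \cite{Lax}. The \emph{flux} of a finite invariant measure $\mu$ on $K$ is the measure $\hat\mu(A)=\mu(\phi_{[0,t]}A)/t$ on $\Sigma$, which does not depend on $t\in(0,t_0]$.

\begin{lemma}\label{lemma:rounding}
Let $\cQ$ be a finite family of disjoint Borel subsets of $\Sigma$, each of flux at most $1$. Assume that their union $U$ meets every open orbit arc of length $T$ in $\supp\mu$. Then there are a subfamily $\cQ'$ with $\#\cQ'\ge\mu(K)/T$, a permutation $\sigma$ of $\cQ'$, and points $x_Q\in Q\cap\supp\mu$ for $Q\in\cQ'$, such that the first return of $x_Q$ to $U$ lies in $\sigma Q$.
\end{lemma}

\begin{proof}
The first return map to $U$ preserves $\hat\mu$, and $\mu(K)\le T\hat\mu(U)$. Let $p_{QQ'}$ be the flux of the set of points of $Q$ whose first return lies in $Q'$. The row and the column of index $Q$ both have sum $\hat\mu(Q)$. Adding $1-\hat\mu(Q)$ to the diagonal entries gives a doubly stochastic matrix. By Birkhoff's theorem, this matrix is the expectation of the matrix of a random permutation $\sigma$.

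The set $\cQ'=\set{Q:p_{Q,\sigma Q}>0}$ is $\sigma$-invariant, since its complement consists of fixed points. Its expected cardinality is at least $\sum p_{QQ'}=\hat\mu(U)$. So some value of $\sigma$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:isolated}]
\emph{Step 1: orbits with bounded multiplicity.} Choose $\mu_0\in\mathcal{M}$ that gives mass at most $2\epsilon/\cC_\infty(\epsilon)$ to every ball of radius $\epsilon$. Let $\cQ$ be the partition of $\Sigma_0$ by the grid of mesh $\epsilon$. For $Q\in\cQ$ we have $\hat\mu_0(Q)=\mu_0(\phi_{[0,\epsilon]}Q)/\epsilon\le C/\cC_\infty(\epsilon)$. Lemma \ref{lemma:rounding} therefore applies to $C^{-1}\cC_\infty(\epsilon)\mu_0$ with $T=T_0$.

Close the resulting first return arcs by Proposition \ref{proposition:closing}(i). The closing has total length at least $c\,\cC_\infty(\epsilon)$. It consists of arcs of length at most $2T_0$ that start within $C\epsilon$ of distinct cubes. By \ref{F1}, at most $n_0$ of its crossings occur within $\epsilon$ of any given point of $\Sigma_0$, where $n_0$ does not depend on $\epsilon$. In particular, it covers each orbit at most $n_0$ times. Its image $\Gamma_0$ and the set $Z=\Gamma_0\cap\Sigma$ thus satisfy
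\begin{equation}\label{eq:multiplicity}
|\Gamma_0|\ge c\,\cC_\infty(\epsilon),\qquad\#\set{y\in Z:|y-x|\le\epsilon}\le n_0\ \textup{ for }x\in\Sigma_0.
\end{equation}

\emph{Step 2: clusters.} Let $A\ge4$ be a constant, to be fixed in Step 3, and let $\rho=\eta\epsilon$ with $\eta\in(0,1)$. Call $x\in Z\cap\Sigma_0$ \emph{good} if no $y\in Z$ satisfies $\rho<|x-y|\le A\rho$. We claim that there are $T_1$ and $\eta$, independent of $\epsilon$, such that every open arc of length $T_1$ in $\Gamma_0$ contains a good point when $\epsilon$ is small.

Such an arc passes successively through points $x_1,\dots,x_p$ of $\Sigma_0$, with $p=\lfloor T_1/T_0\rfloor$. Suppose that for each $i$ there is $y_i\in Z$ with $\rho<|x_i-y_i|\le A\rho$. The holonomy from $x_i$ back to $x_1$ maps $y_i$ to a point of $Z$. This point is within $\epsilon$ of $x_1$ if $\eta$ is small in terms of $A$ and $T_1$. By \eqref{eq:multiplicity}, at least $p/n_0$ indices give the same point. If $p$ is large, three of them satisfy $i<j<k$ and $\min(j-i,k-j)\ge p/(3n_0)$.

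The holonomies $F_-$ and $F_+$ from $x_j$ to $x_i$ and $x_k$ map $y_j$ to $y_i$ and $y_k$. By Taylor's formula, $|DF_\pm(x_j)(y_j-x_j)|\le2A\rho$ for small $\epsilon$. Then \eqref{eq:hyperbolic} gives $\rho\le CA\rho e^{-cp/n_0}$. This is false if $T_1$ is large in terms of $A$ and $n_0$, which proves the claim.

For a good point $x$, let $Q(x)=\set{y\in Z:|y-x|\le\rho}$. If $x,x'$ are good, then either $|x-x'|>A\rho$ and $Q(x)\cap Q(x')=\emptyset$, or $|x-x'|\le\rho$ and $Q(x)=Q(x')$.

\emph{Step 3: separated orbits.} Apply Lemma \ref{lemma:rounding} to the family of the sets $Q(x)$ and to $n_0^{-1}$ times the length measure on $\Gamma_0$, with $T=T_1$. We get at least $c\,\cC_\infty(\epsilon)$ arcs of $\Gamma_0$, indexed by $Q\in\cQ'$. The arc of index $Q$ goes from $Q$ to $\sigma Q$ and meets no set $Q(x)$ in between. Let $\gamma:\mathbb{T}\to K$ be their closing. It shadows them within $\mathcal{O}(\rho)$. Here and until $A$ is fixed, the implied constants do not depend on $A$ or $T_1$.

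Let $Q=Q(x)\in\cQ'$, with $x$ good. There is a crossing $t_Q\in\mathbb{T}$ within $\mathcal{O}(\rho)$ of the beginning of the interval of index $Q$, and $|\gamma(t_Q)-x|\le C_1\rho$. Consider now any crossing $t$ with $|\gamma(t)-x|\le A\rho/2$. The point shadowed by $\gamma(t)$ belongs to $\Gamma_0$. Moving it along the flow for a time $\mathcal{O}(\rho)$, we get a point $y\in Z$ with $|y-\gamma(t)|\le C_1\rho$, after increasing $C_1\ge1$ if needed.

We fix $A=4C_1$. Then $|y-x|\le A\rho$, so $y\in Q$ because $x$ is good. Our arcs meet $Q$ only at the beginning of the arc of index $Q$ and at the end of the arc of index $\sigma^{-1}Q$. Extending the arcs by a time $\mathcal{O}(\rho)$ creates no new crossing. Hence $t$ is within $\mathcal{O}(\rho)$ of $t_Q$, and so $t=t_Q$. We have shown that
\begin{equation}\label{eq:unique}
t_Q\textup{ is the only crossing }t\textup{ with }|\gamma(t)-\gamma(t_Q)|\le C_1\rho.
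\end{equation}

Let $t_1,t_2$ be crossings with $|\gamma(t_1)-\gamma(t_2)|\le c_1\epsilon$. There are $Q\in\cQ'$ and $\tau\in[0,2T_1+1]$ with $t_1+\tau=t_Q$. If the constant $c_1$ is small enough, there is then a crossing $t_2+\tau'$ with $\tau'=\tau+\mathcal{O}(\epsilon)$ and $|\gamma(t_2+\tau')-\gamma(t_Q)|\le C_1\rho$. By \eqref{eq:unique}, $t_1$ and $t_2$ are within $\mathcal{O}(\epsilon)$ of each other in $\mathbb{T}$, hence equal. It follows that $\gamma$ is injective, so that its image $\Gamma$ satisfies $|\Gamma|\ge c\,\cC_\infty(\epsilon)$. It also follows that distinct points of $\Gamma\cap\Sigma$ are more than $c_1\epsilon$ apart.

\emph{Step 4: isolation.} Consider a periodic orbit in $K$ that is not contained in $\Gamma$. Among its points in $\Sigma_0$, let $x$ maximize the distance to $\Gamma\cap\Sigma$. Call this distance $\delta>0$, and let $y\in\Gamma\cap\Sigma$ realize it. We may assume $\delta\le\epsilon$. By \eqref{eq:hyperbolic}, there is a holonomy $F$ of bounded time such that $F(x)\in\Sigma_0$ and $2\delta\le|F(x)-F(y)|\le C\delta$. By maximality, some $y'\in\Gamma\cap\Sigma$ is within $\delta$ of $F(x)$. The points $y'$ and $F(y)$ of $\Gamma\cap\Sigma$ are distinct, so $(C+1)\delta\ge c_1\epsilon$.
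\end{proof}

\subsection{Counting periodic orbits with a cutoff}\label{subsection:counting}

A \emph{weight} is a $G^s$ function $w:\Sigma\to\CC$ equal to $1$ outside $\Sigma_1$. For $\gamma\in\mathfrak{P}$, let $w(\gamma)$ be the product of the values of $w$ at the crossings of $\gamma$, viewed as elements of $\R/T_\gamma\mathbb{Z}$. Define $\Delta(z,w)$ by inserting the factor $w(\gamma)$ in the sum in \eqref{eq:determinant}, so that $d(z)=\Delta(z,1)$.

The number of periodic orbits grows at most exponentially with the length \cite{Bowen}, and $\gamma$ has at most $T_\gamma/t_0$ crossings. Hence there is $C_*\ge1$ such that the series converges absolutely, with
\begin{equation}\label{eq:halfplane}
|\Delta(z,w)-1|\le\tfrac12,\quad\textup{whenever }\re z\ge C_*(1+\log\sup|w|).
\end{equation}

The set $\set{(x,t)\in\Sigma\times(0,\infty):\phi_tx\in\Sigma}$ is a $G^s$ manifold, which is locally a graph over $\Sigma$. Let $\mathcal{B}$ be the compact subset where $x,\phi_tx\in K\cap\Sigma_1$ and $t\le T_0$. Cover $\mathcal{B}$ by finitely many graphs of functions $\tau_b:U_b\to[t_0,T_0+1]$. Here each $U_b$ is a small ball, and the holonomy $F_b=\phi_{\tau_b}$ is defined near $\overline{U}_b$. A partition of unity gives $G^s$ functions $\chi_b\ge0$, compactly supported in $U_b$, such that
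\begin{equation}\label{eq:partition}
\sum_{b\,:\,x\in U_b,\ \tau_b(x)=t}\chi_b(x)=1\quad\textup{for }(x,t)\in\mathcal{B}.
\end{equation}
We take the $U_b$ so small that the arcs $\phi_{[0,\tau_b(x)]}x$, $x\in U_b$, stay in an isolating neighbourhood of $K$.

Trivialize $E$ over $\Sigma$, and let $N_b(x)$ be the transpose of the matrix of $\Phi_{\tau_b(x)}:E_x\to E_{F_b(x)}$. We define the transfer operator $\mathcal{L}f=\sum_bg_b\,f\circ F_b$, where
\begin{equation*}
g_b(x)=\chi_b(x)e^{-z\tau_b(x)}N_b(x)\,(\chi w)(x)\prod_{\substack{0<t<\tau_b(x)\\\phi_tx\in\Sigma}}((1-\chi)w)(\phi_tx).
\end{equation*}
One may think of an orbit as stopping at each crossing with probability $\chi$.

The function $(1-\chi)w$ equals $1$ outside the compact set $\Sigma_1$. So, if $U_b$ is small, the last product is a fixed finite product of compositions of this function with holonomies. Consequently $g_b$ is $G^s$. Moreover, for each $R$ there is $R'$ such that $(z,w)\mapsto g_b$ is holomorphic, for the norms $\n{\cdot}_R$ on weights and $\n{\cdot}_{R'}$ on $g_b$. When $w=1$, we have $\n{g_b}_{R'}\le Ce^{C|z|}$.

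For a word $\mathbf{b}=(b_1,\dots,b_p)$, let $F_{\mathbf{b}}=F_{b_p}\circ\dots\circ F_{b_1}$, and let $g_{\mathbf{b}}=g_{b_1}\cdot(g_{b_2}\circ F_{b_1})\cdots$ be the coefficient of $f\circ F_{\mathbf{b}}$ in $\mathcal{L}^pf$. A fixed point of $F_{\mathbf{b}}$ lies on a periodic orbit in the isolating neighbourhood. It therefore belongs to $K$ and is non-degenerate. We set
\begin{equation*}
\tr^\flat\mathcal{L}^p=\sum_{\mathbf{b}}\sum_{F_{\mathbf{b}}(x)=x}\frac{\tr g_{\mathbf{b}}(x)}{|\det(I-DF_{\mathbf{b}}(x))|}.
\end{equation*}

\begin{lemma}\label{lemma:counting}
Let $w$ be a weight. If $\re z$ is large, then $\sum_p2^p|\tr^\flat\mathcal{L}^p|<\infty$ and $\Delta(z,w)=\exp(-\sum_{p\ge1}p^{-1}\tr^\flat\mathcal{L}^p)$.
\end{lemma}

\begin{proof}
A fixed point of $F_{\mathbf{b}}$ determines an orbit $\gamma\in\mathfrak{P}$, a subset $S$ of cardinality $p$ of the set $I_\gamma\subseteq\R/T_\gamma\mathbb{Z}$ of its crossings, and a first element of $S$. The last two data are defined up to the free action of the translations by multiples of $T_\gamma^\#$, which form a group of order $T_\gamma/T_\gamma^\#$.

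Let $\pi(S)=\prod_S\chi\prod_{I_\gamma\setminus S}(1-\chi)$. If $\pi(S)\ne0$, then $S$ contains all the crossings that occur in $\Sigma_0$, and only crossings that occur in $\Sigma_1$. Consecutive elements of $S$ then define points of $\mathcal{B}$, and by \eqref{eq:partition} the factors $\chi_b$ disappear when we sum over $\mathbf{b}$. The contribution of $\gamma$ to $\sum_pp^{-1}\tr^\flat\mathcal{L}^p$ is thus
\begin{equation*}
\frac{T_\gamma^\#}{T_\gamma}\frac{\tr(\Phi_\gamma)w(\gamma)e^{-zT_\gamma}}{|\det(I-\mathcal{P}_\gamma)|}\sum_{S\ne\emptyset}\pi(S).
\end{equation*}
The last sum equals $1-\prod_{I_\gamma}(1-\chi)$, which is $1$ because $\gamma$ meets $\Sigma_0$. Since $\pi(S)\ge0$ and $p\le T_\gamma/t_0$, all the series converge absolutely for large $\re z$, even with the factor $2^p$.
\end{proof}

We can now state the main estimate on the determinant.

\begin{lemma}\label{lemma:main}
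\begin{enumerate}[label=(\roman*)]
\item For every weight $w$, the function $\Delta(\cdot,w)$ extends to an entire function. For every $R$, this extension is jointly holomorphic in $z$ and $w$, on the affine space of weights with $\n{w}_R<\infty$.
\item Let $q=1/(ms)$. For large $r$, we have $\cT(4r)\le C+Cr^n\cC_q(r^{1-s})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:upper}]
By \eqref{eq:halfplane} and Jensen's formula centred at $C_*$, we have $N(r)\le C(1+\cT(4r))$ for large $r$. The theorem follows from Lemma \ref{lemma:main}(ii), since $\cC_q\ge c$ by Theorem \ref{theorem:capacities}(i).
\end{proof}

\section{Dynamical determinants at the scale \texorpdfstring{$r^{1-s}$}{r\^{}(1-s)}}\label{section:determinants}

This section contains the proof of Lemma \ref{lemma:main}. Let $r$ be large and let $\epsilon=r^{1-s}$.

We start with the escape function of \cite{J26}. For $x\in K\cap\overline{\Sigma}$, view $\xi\in\R^m$ as a linear form on $T_xM$ that vanishes on $X$. Let
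\begin{equation*}
G(x,\xi)=\big|\xi|_{E_\st}\big|^{1/s}-\big|\xi|_{E_\un}\big|^{1/s}.
\end{equation*}
The norms come from a continuous adapted metric, for which $D\phi_t$ strictly contracts $E_\st$ and strictly expands $E_\un$ for all $t>0$. Extend $G$ to a continuous function on $\R^m\times\R^m$, homogeneous of degree $1/s$ in $\xi$.

If $x\in K\cap\supp\chi_b$ and $\xi'\ne0$, then $G(x,DF_b(x)^\top\xi')<G(F_b(x),\xi')$. By compactness and homogeneity, there are $\varpi,c>0$ such that, with $\varrho=|\xi|+|\xi'|$,
\begin{equation}\label{eq:escape}
G(a,\xi)-G(a',\xi')\le-c\varrho^{1/s}
\end{equation}
as soon as some $x\in\supp\chi_b$ satisfies
\begin{equation*}
\max\big(\dist(x,K),|a-x|,|a'-F_b(x)|\big)\le\varpi\quad\textup{and}\quad|DF_b(x)^\top\xi'-\xi|\le\varpi\varrho.
\end{equation*}

Next we write $\mathcal{L}$ as a matrix. Let $\vartheta$ be given by Lemma \ref{lemma:cutoff} with $c_0=1/4$ and $R=1$. For $a\in\epsilon\mathbb{Z}^m$, let $\theta_a$ and $\tilde\theta_a$ be the convolutions of $\vartheta$ with the indicator functions of the cubes centred at $a$ with sides $\epsilon$ and $3\epsilon$. Then $\sum_a\theta_a=1$ and $\tilde\theta_a\theta_a=\theta_a$. These functions are supported in $a+(-\epsilon,\epsilon)^m$ and $a+(-2\epsilon,2\epsilon)^m$ respectively. Let $\mathcal{A}$ be the set of $a$ such that $\supp\theta_a$ meets $K\cap\Sigma_1$. The function $\Theta=\sum_{a\in\mathcal{A}}\theta_a$ equals $1$ on $K\cap\Sigma_1$.

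An \emph{index} is a triple $j=(a,\xi,k)$ with $a\in\mathcal{A}$, $\xi\in\frac{\pi}{2\epsilon}\mathbb{Z}^m$ and $1\le k\le\operatorname{rank}E$. We write $a_j$ and $\xi_j$ for its first two components. With $(\mathbf{e}_k)$ the canonical basis of the fibre, let
\begin{equation*}
e_j(x)=\tilde\theta_a(x)e^{i\xi\cdot x}\mathbf{e}_k,\qquad l_j(f)=(4\epsilon)^{-m}\int\theta_a(x)e^{-i\xi\cdot x}f_k(x)\mathrm{d}x.
\end{equation*}
For smooth $f$, Fourier series on cubes of side $4\epsilon$ give $\sum_jl_j(f)e_j=\Theta f$, with uniform convergence. For a small $\kappa>0$, define
\begin{equation*}
\mathsf{M}_{jj'}=e^{\kappa(G(a_j,\xi_j)-G(a_{j'},\xi_{j'}))}\,l_j(\mathcal{L}e_{j'}).
\end{equation*}

\begin{lemma}\label{lemma:entries}
For every $R>0$ there are $\kappa,c,C>0$, independent of $r$, $z$ and $w$, such that
\begin{equation*}
|\mathsf{M}_{jj'}|\le\max_b\n{g_b}_R\exp\big(Cr-c|\xi_j|^{1/s}-c|\xi_{j'}|^{1/s}\big).
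\end{equation*}
\end{lemma}

\begin{proof}
Let $j=(a,\xi,k)$, $j'=(a',\xi',k')$ and $\varrho=|\xi|+|\xi'|$. The number $l_j(\mathcal{L}e_{j'})$ is a sum over $b$ of integrals as in Lemma \ref{lemma:phase}, with $F=F_b$ and
\begin{equation*}
h=(4\epsilon)^{-m}\,\theta_a\,(g_b)_{kk'}\,(\tilde\theta_{a'}\circ F_b).
\end{equation*}
By Lemma \ref{lemma:cutoff}, $\n{h}_{R'}\le e^{Cr}\n{g_b}_R$ for some $R'$ that depends only on $R$.

Suppose that $|DF_b^\top\xi'-\xi|\le\varpi\varrho$ at some point of $\supp h$. Since $\epsilon$ is small, \eqref{eq:escape} applies, and it suffices to bound the integral by $C\sup|h|$. Otherwise, Lemma \ref{lemma:phase} gives a factor $\exp(-\varrho^{1/s}/C)$. This absorbs the factor $\exp(C\kappa\varrho^{1/s})$ coming from $G$, provided $\kappa$ is small.
\end{proof}

The entries of $\mathsf{M}$ are therefore absolutely summable, and $\mathsf{M}$ is of trace class on $\ell^2$.

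\begin{lemma}\label{lemma:trace}
For every $p\ge1$, we have $\tr\mathsf{M}^p=\tr^\flat\mathcal{L}^p$.
\end{lemma}

\begin{proof}
The factors involving $G$ cancel along cycles of indices. Summing the Fourier series, we get the absolutely convergent expansion
\begin{equation*}
\tr\mathsf{M}^p=\sum_jl_j\big(\mathcal{L}(\Theta\mathcal{L})^{p-1}e_j\big).
\end{equation*}
Insert the factor $e^{-t|\xi_j|^2}$ and let $t\to0$. For given $a$ and $\mathbf{b}$, the sum over $\xi$ and $k$ is
\begin{equation*}
\int\theta_a(x)\tilde\theta_a(F_{\mathbf{b}}(x))\Theta_{\mathbf{b}}(x)\tr g_{\mathbf{b}}(x)\,\mathcal{K}_t(F_{\mathbf{b}}(x)-x)\mathrm{d}x.
\end{equation*}
Here $\mathcal{K}_t$ is the heat kernel of $\R^m/4\epsilon\mathbb{Z}^m$, and $\Theta_{\mathbf{b}}(x)$ is the product of the values of $\Theta$ at the $p-1$ intermediate points.

On the support of the integrand, $F_{\mathbf{b}}(x)-x$ lies in $(-3\epsilon,3\epsilon)^m$, which contains no non-zero point of $4\epsilon\mathbb{Z}^m$. The fixed points of $F_{\mathbf{b}}$ being non-degenerate, the integral tends to
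\begin{equation*}
\sum_{F_{\mathbf{b}}(x)=x}\frac{\theta_a(x)\Theta_{\mathbf{b}}(x)\tr g_{\mathbf{b}}(x)}{|\det(I-DF_{\mathbf{b}}(x))|}.
\end{equation*}
If $x$ is a fixed point with $g_{\mathbf{b}}(x)\ne0$, then $x$ and the intermediate points lie in $K\cap\Sigma_1$, where $\Theta=1$. Summing over $a$ and $\mathbf{b}$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}(i)]
For small $y$, we have $\det(I-y\mathsf{M})=\exp(-\sum_py^p\tr\mathsf{M}^p/p)$. When $\re z$ is large, Lemmas \ref{lemma:counting} and \ref{lemma:trace} extend this identity to $y=1$ and give
\begin{equation}\label{eq:fredholm}
\Delta(z,w)=\det(I-\mathsf{M}).
\end{equation}
Fix $r$. By Lemma \ref{lemma:entries}, $\mathsf{M}$ is a bounded linear function of $(g_b)_b$ with values in the trace class. The right-hand side of \eqref{eq:fredholm} is thus holomorphic in $(z,w)$.
\end{proof}

By analytic continuation, \eqref{eq:fredholm} holds for every $z\in\CC$ and every large $r$. We now use the position of the zero entries of $\mathsf{M}$. For a finite set $I$ of indices, let $\mathsf{M}_I$ be the corresponding principal submatrix, and let $n_a=\#\set{j\in I:a_j=a}$. Recall that $q=1/(ms)<1$.

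\begin{lemma}\label{lemma:minor}
If $I\ne\emptyset$ and $\det\mathsf{M}_I\ne0$, then $\sum_an_a^{1+q}\ge c\,(\#I)^{1+q}\,\cC_q(\epsilon)^{-q}$.
\end{lemma}

\begin{proof}
There is a permutation $\sigma$ of $I$ with $\mathsf{M}_{j,\sigma j}\ne0$ for all $j$. For each $j$ there are then $b$ and $x\in\supp\chi_b\cap\supp\theta_{a_j}$ such that $F_b(x)\in\supp\tilde\theta_{a_{\sigma j}}$. Let $\tau_j=\tau_b(x)$, and choose $x_j\in K\cap\supp\theta_{a_j}$. We have $\dist(\phi_{\tau_j}x_j,x_{\sigma j})\le C\epsilon$.

Let $\mu\in\mathcal{M}$ be the image of the normalized length measure under the closing of these arcs. The closing has $\#I$ arcs, of lengths between $t_0/2$ and $2T_0+2$. The arc of index $j$ starts within $C\epsilon$ of $a_j$.

For $a,a'\in\mathcal{A}$, write $a\sim a'$ if $a'$ is within $L\epsilon$ of $\phi_{[-L,L]}a$, where $L$ is a large constant. By \ref{F1}, each point of $\mathcal{A}$ is related to a bounded number of others, in either direction. Let $x$ lie on the arc of index $j$. Only arcs of index $j'$ with $a_j\sim a_{j'}$ can meet $B(x,\epsilon)$. So \ref{F2} gives $\mu(B(x,\epsilon))\le C\epsilon(\#I)^{-1}\sum_{a':\,a_j\sim a'}n_{a'}$. Therefore
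\begin{equation*}
\Big(\frac{\epsilon}{\cC_q(\epsilon)}\Big)^q\le\int\mu(B(x,\epsilon))^q\mathrm{d}\mu(x)\le\frac{C\epsilon^q}{(\#I)^{1+q}}\sum_{a\sim a'}n_an_{a'}^q.
\end{equation*}
We conclude with the inequality $n_an_{a'}^q\le n_a^{1+q}+n_{a'}^{1+q}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}(ii)]
Let $w=1$ and $|z|\le4r$. We use the expansion $d(z)=\sum_I(-1)^{\#I}\det\mathsf{M}_I$ over finite sets of indices. By Lemma \ref{lemma:entries}, for some $c_2>0$,
\begin{equation*}
|\det\mathsf{M}_I|\le(\#I)!\prod_{j\in I}\exp(Cr-3c_2|\xi_j|^{1/s}).
\end{equation*}
The number of indices with $|\xi_j|\le\varrho$ is at most $C(\epsilon^{-1}+\varrho)^m\le\exp(Cr+c_2\varrho^{1/s})$. Ordering $I$ by increasing $|\xi_j|$, we deduce $(\#I)!\le\prod_{j\in I}\exp(Cr+c_2|\xi_j|^{1/s})$. Hence $|\det\mathsf{M}_I|\le e^{W(I)}\prod_{j\in I}p_j$, where
\begin{equation*}
W(I)=\sum_{j\in I}(Cr-c_2|\xi_j|^{1/s}),\qquad p_j=\exp(-r-c_2|\xi_j|^{1/s}).
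\end{equation*}
Since $\sum_jp_j\le Ce^{-r}\epsilon^{-m}\le C$, we have $\sum_I\prod_{j\in I}p_j\le C$. It thus suffices to prove that $W(I)\le Cr^n\cC_q(\epsilon)$ when $\det\mathsf{M}_I\ne0$ and $W(I)>0$.

At most $C(1+\epsilon\varrho)^m$ indices satisfy $a_j=a$ and $|\xi_j|\le\varrho$. So at least half of the $n_a$ elements of $I$ with $a_j=a$ satisfy $1+\epsilon|\xi_j|\ge cn_a^{1/m}$. As $\epsilon^{-1/s}=r^{1-1/s}$, these elements satisfy $|\xi_j|^{1/s}\ge cr(n_a/r^m)^q-r$. Consequently,
\begin{equation*}
0<W(I)\le Cr\,\#I-cr^{1-mq}\sum_an_a^{1+q}.
\end{equation*}
In particular $\sum_an_a^{1+q}\le Cr^{mq}\,\#I$. Lemma \ref{lemma:minor} then gives $\#I\le Cr^m\cC_q(\epsilon)$, and so $W(I)\le Cr^{m+1}\cC_q(\epsilon)$.
\end{proof}

\section{Random time changes}\label{section:lower}

In this section we prove Theorem \ref{theorem:lower}. Let $\Psi(r)=r^n\cC_\infty(r^{1-s})$, so that $\Psi(r)\ge cr^n$. A ball is covered by a bounded number of balls of half its radius. Hence $\Psi(r')\asymp\Psi(r)$ for $r\le r'\le2r$, and there is $a_0>0$ such that
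\begin{equation}\label{eq:doubling}
\Psi(\lambda r)\le C\lambda^{a_0}\Psi(r)\quad\textup{for }\lambda\ge1\textup{ and large }r.
\end{equation}

Fix a real $G^s$ function $\beta$ of integral $1$ with compact support in $(0,t_0)$. Let $v$ be a small real $G^s$ function supported in $\Sigma_1$. Define $V(\phi_tx)=\beta(t)v(x)$ for $(x,t)\in\Sigma\times(0,t_0)$, and $V=0$ elsewhere. The corresponding time change adds to $T_\gamma$ the sum of the values of $v$ at the crossings of $\gamma$. Its dynamical determinant is therefore
\begin{equation*}
d_v(z)=\Delta(z,e^{-zv}).
\end{equation*}
Indeed, both sides are entire by Lemma \ref{lemma:main}(i), and they agree for large real $z$.

Fix $R$ such that $\n{\chi}_R<\infty$. For large $r$, let $\Gamma_r$ and $c$ be given by Proposition \ref{proposition:isolated} with $\epsilon=r^{1-s}$. Lemma \ref{lemma:cutoff} provides a function $\psi_r:\R^m\to[0,1]$ with $\n{\psi_r}_R\le e^{Cr}$, which equals $1$ on $\Gamma_r\cap\Sigma$ and vanishes at distance at least $c\epsilon$ from this set. Let $u_r=\chi(1-\psi_r)$. The weight $1-u_r$ satisfies, for $\gamma\in\mathfrak{P}$,
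\begin{equation}\label{eq:selection}
(1-u_r)(\gamma)=\begin{cases}1&\textup{if }\gamma\subseteq\Gamma_r,\\0&\textup{otherwise.}\end{cases}
\end{equation}
Fix $B_0\ge4C_*$ such that $\n{u_r}_R\le e^{(B_0-1)r}$ for all large $r$.

The next lemma treats one scale. Its constant is uniform in $v'$, which will contain the perturbations made at all the other scales.

\begin{lemma}\label{lemma:onescale}
There is $C>0$ with the following property. Let $r\ge C$, and let $v'$ be a real function supported in $\Sigma_1$ such that $\n{v'}_R\le\min(t_0/2,1/(3B_0))$. Let $t$ and $\zeta$ be independent and uniformly distributed in $[0,e^{-B_0r}]$, and set
\begin{equation*}
v=v'+\zeta\log(1-tu_r).
\end{equation*}
Then $\max_{|z|\le Cr}|\Delta(z,e^{-zv})|\ge\exp(\Psi(r)/C)$ with probability at least $1-C/r$.
\end{lemma}

\begin{proof}
Consider the entire function of two variables
\begin{equation*}
f_1(z,t)=\Delta\big(z,e^{-zv'}(1-tu_r)\big).
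\end{equation*}
If $|z-2B_0r|\le B_0r$ and $|t|\le e^r$, the weight is bounded by $2e^{2r}$ and $\re z\ge4C_*r$. By \eqref{eq:halfplane}, we have $|f_1-1|\le1/2$ there.

By \eqref{eq:selection}, $f_1(\cdot,1)$ is the product of the functions $d_{\gamma,T_\gamma'}$ over the primitive orbits $\gamma\subseteq\Gamma_r$. Here $T_\gamma'-T_\gamma$ is the sum of the values of $v'$ at the crossings of $\gamma$, so $|T_\gamma'-T_\gamma|\le T_\gamma/2$. By Lemma \ref{lemma:single}, this product has at least $cr^n|\Gamma_r|\ge c\Psi(r)$ zeros of modulus at most $r$. Jensen's formula centred at $2B_0r$ gives a point $z_0$ with $|z_0|\le8B_0r$ and $|f_1(z_0,1)|\ge e^{c\Psi(r)}$.

We apply Lemma \ref{lemma:propagation}. With probability at least $1-4/r$ in $t$, there is $z_1$ with $|z_1|=Cr$ and $|f_1(z_1,t)|\ge e^{c\Psi(r)}$. Fix such a $t$ and consider
\begin{equation*}
f_2(z,\zeta)=\Delta\big(z,\exp(-zv'-z\zeta\log(1-tu_r))\big).
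\end{equation*}
This function is entire on $\CC^2$, because $\n{tu_r}_R\le e^{-r}$. Since $|\log(1-tu_r)|\le2e^{-B_0r}$, the estimate \eqref{eq:halfplane} again gives $|f_2-1|\le1/2$ for $|z-2B_0r|\le B_0r$ and $|\zeta|\le e^r$. Moreover,
\begin{equation*}
f_2(z_1,-1/z_1)=f_1(z_1,t).
\end{equation*}
A second application of Lemma \ref{lemma:propagation}, now in the variable $\zeta$, ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:lower}]
Let $j_0$ be large, and let $r_j=2^j$ for $j\ge j_0$. Choose all the $t_j$ and $\zeta_j$ independently, uniformly in $[0,e^{-B_0r_j}]$, and set
\begin{equation*}
v=\sum_{j\ge j_0}\zeta_j\log(1-t_ju_{r_j}).
\end{equation*}
The term of index $j$ has norm $\n{\cdot}_R$ at most $2e^{-r_j}$. The associated time change is thus arbitrarily small when $j_0$ is large.

Apply Lemma \ref{lemma:onescale} conditionally on all the variables other than $t_j$ and $\zeta_j$. We find that $\cT_{d_v}(Cr_j)\ge\Psi(r_j)/C$ with probability at least $1-C2^{-j}$. By the Borel--Cantelli lemma, almost surely this holds for all large $j$. Fix such a $v$, and let $N$ and $\cT$ refer to $d_v$. Since $\cT$ is non-decreasing, \eqref{eq:doubling} gives $\cT(r)\ge c\Psi(r)$ for all large $r$.

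The determinant $d_v$ is within $1/2$ of $1$ on a right half-plane. Lemma \ref{lemma:zeros} therefore gives, for every $p\ge1$, all large $r$ and all $\lambda\ge4$,
\begin{equation}\label{eq:zeros}
\Psi(r)\le C_p\big(1+N(\lambda r)\log\lambda+\lambda^{-p}\cT(\lambda r)\big).
\end{equation}
By Theorems \ref{theorem:upper} and \ref{theorem:capacities}(i), $\cT$ grows at most polynomially. Given $\eta>0$, take $\lambda=r^\eta$, and take $p$ so large that the last term in \eqref{eq:zeros} is bounded. We get
\begin{equation*}
N(r^{1+\eta})\ge\frac{c\Psi(r)}{\log r}\ge\frac{cr^{-a_0\eta}\Psi(r^{1+\eta})}{\log r}.
\end{equation*}
As $\eta$ is arbitrary, $N(r)\ge r^{-o(1)}\Psi(r)$.

Assume finally that $\cC_q\asymp\cC_\infty$. By Theorem \ref{theorem:upper}, $N$ and $\cT$ are $\mathcal{O}(\Psi)$, and in particular $\cT(\lambda r)\le C\lambda^{a_0}\Psi(r)$. Fix $p>a_0$, and then a large constant $\lambda$. The last term in \eqref{eq:zeros} is absorbed by the left-hand side, and we obtain $N(\lambda r)\ge c\Psi(r)\ge c\Psi(\lambda r)$.
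\end{proof}

\section{Estimates on the capacities}\label{section:capacities}

It remains to prove Theorem \ref{theorem:capacities}. The proof does not use Theorems \ref{theorem:upper} and \ref{theorem:lower}. The inequality $\cC_\infty\le\cC_q$ is clear, so it suffices to prove the upper bounds for finite $q$ and the lower bounds for $q=\infty$. For the upper bounds, we look for a small set that every orbit visits often.

\begin{lemma}\label{lemma:hole}
Let $H\subseteq K$ be covered by $k$ sets of diameter less than $\epsilon$. Assume that for every $x\in K$ there is an integer $j\in[-L,L]$ with $\phi_jx\in H$. Then $\cC_q(\epsilon)\le\epsilon k(2L+1)^{1+1/q}$.
\end{lemma}

\begin{proof}
We may take the covering sets $Q_1,\dots,Q_k$ Borel and disjoint. For $\mu\in\mathcal{M}$, invariance gives $\sum_i\mu(Q_i)\ge1/(2L+1)$. By H\"older's inequality,
\begin{equation*}
\int\mu(B(x,\epsilon))^q\mathrm{d}\mu(x)\ge\sum_i\mu(Q_i)^{1+q}\ge k^{-q}(2L+1)^{-1-q}.\qedhere
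\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:capacities}(i) and (ii)]
By \ref{F2} and invariance, every $\mu\in\mathcal{M}$ satisfies $\mu(B(x,\epsilon))\le C\epsilon$. Hence $\cC_\infty\ge c$. Lemma \ref{lemma:hole} with $H=K$ and $L=0$ completes the proof of (i). In (ii), the upper bound on the measure of balls gives $\cC_\infty(\epsilon)\ge c\epsilon^{-\alpha}$, and the lower bound gives $\Cov(\epsilon)\le C\epsilon^{-1-\alpha}$.
\end{proof}

From now on, $\ell=\log(1/\epsilon)$. Let $a^\un,a^\st$ be positive continuous functions on $K$ such that, for $x\in K$ and $t\ge0$,
\begin{equation}\label{eq:rates}
\n{D\phi_t(x)}\le C\exp(S_0^ta^\un(x)),\qquad\n{D\phi_{-t}(x)}\le C\exp(S_{-t}^0a^\st(x)).
\end{equation}
For (iii) we take $a^\un=a^\st=\Lambda$. For (iv) we take $a^\un=J^\un/\dim E_\un$ and $a^\st=J^\st/\dim E_\st$. Their integrals against an ergodic measure $\mu$ are then $\lambda_\un(\mu)$ and $\lambda_\st(\mu)$.

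\begin{remark}\label{remark:distortion}
Let $\eta>0$, and let $\delta$ be small in terms of $\eta$. Let $x\in K$, $t_-\le0\le t_+$, $y\in B_{2\delta}(x;t_-,t_+)$ and $t\in[t_-,t_+]$. Then $\n{D\phi_t(y)}$ is at most $C_\eta e^{\eta|t|}$ times the bound that \eqref{eq:rates} gives for $\n{D\phi_t(x)}$. To see this, choose $T$ with $2C\le e^{\eta T}$, and use the chain rule on blocks of length $T$ together with the uniform continuity of $D\phi_{\pm T}$. Likewise, the Jacobians of $\phi_t$ at $x$ and $y$ differ by a factor at most $e^{\eta|t|}$, because $\operatorname{div}X$ is uniformly continuous.
\end{remark}

\begin{lemma}\label{lemma:covering}
For every $\eta>0$ there are $\delta,C>0$ with the following property. Let $x\in K$ and $t_-\le0\le t_+$ satisfy $S_0^{t_+}a^\un(x)\le\ell$ and $S_{t_-}^0a^\st(x)\le\ell$. Then $B_\delta(x;t_-,t_+)$ is covered by at most
\begin{equation*}
C\epsilon^{-n-\eta}\exp\big(-S_0^{t_+}J^\un(x)-S_{t_-}^0J^\st(x)\big)
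\end{equation*}
sets of diameter less than $\epsilon$.
\end{lemma}

\begin{proof}
Let $\eta'=\eta/(n+1)$, and write $B_\delta$ for the Bowen ball. Since $|t_\pm|\le C\ell$, we can choose $\delta$ so that the losses in Remark \ref{remark:distortion} are at most $C\epsilon^{-\eta'}$. Then $\n{D\phi_t}\le C\epsilon^{-1-\eta'}$ on $B_{2\delta}$ for $t\in[t_-,t_+]$. Let $\epsilon'=c\epsilon^{1+\eta'}$ with $c$ small. A path of length $\epsilon'$ that starts in $B_\delta$ cannot leave $B_{2\delta}$.

The set $\phi_{t_-}(B_{2\delta})$ is a forward Bowen ball. By Proposition \ref{proposition:BR}, its volume is at most $C\exp(-S_{t_-}^{t_+}J^\un(x))$. On $B_{2\delta}$, the Jacobian of $\phi_{t_-}$ is at least $c\epsilon^{\eta'}\exp(S_{t_-}^0(J^\st-J^\un)(x))$. The volume of $B_{2\delta}$ is thus at most
\begin{equation*}
C\epsilon^{-\eta'}\exp\big(-S_0^{t_+}J^\un(x)-S_{t_-}^0J^\st(x)\big).
\end{equation*}
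Comparing volumes bounds the cardinality of a maximal $\epsilon'$-separated subset of $B_\delta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:capacities}(iii)]
Let $J^\pm=(J^\un\pm J^\st)/2$, let $k=\lfloor\ell/\Lambda\rfloor$, and set
\begin{equation*}
H=\set{x\in K:S_0^kJ^-(x)\ge S_{-k}^0J^-(x)-1}.
\end{equation*}
For $x\in K$, the numbers $S_{ik}^{(i+1)k}J^-(x)$, $i\in\mathbb{Z}$, are $\mathcal{O}(k)$. They cannot decrease by $1$ more than $Ck$ times in a row. So $\phi_jx\in H$ for some integer $j$ with $|j|\le Ck^2$.

On $H$ we have $S_0^kJ^\un+S_{-k}^0J^\st\ge S_{-k}^kJ^+-1$. Let $\eta>0$, and let $Z$ be a maximal subset of $H$ that is $\delta$-separated on $[-k,k]$. By Lemma \ref{lemma:covering} and \eqref{eq:pressure}, the set $H$ is covered by at most
\begin{equation*}
C\epsilon^{-n-\eta}\sum_{x\in Z}\exp(-S_{-k}^kJ^+(x))\le C\epsilon^{-n-\eta}e^{2k(P_0+\eta)}
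\end{equation*}
sets of diameter less than $\epsilon$. Proposition \ref{proposition:BR}, applied to $\phi$ and to its inverse, gives $2P_0\le P(-J^\un)+P(-J^\st)\le0$. The bound on $\cC_q$ now follows from Lemma \ref{lemma:hole}.

Assume that $P_0=0$. Then $P(-J^\un)=P(-J^\st)=0$, and the equilibrium state of $-J^+$ is also the equilibrium state of $-J^\un$ and of $-J^\st$. By Proposition \ref{proposition:BR}, $K$ is both an attractor and a repeller. It is thus open, and so it is a connected component of $M$. By the Gibbs property \cite{BR,FH}, two H\"older functions with the same pressure and the same equilibrium state have the same integrals over periodic orbits. Hence $|\det\mathcal{P}_\gamma|=1$ for all $\gamma\in\mathfrak{P}$. A smooth transitive Anosov flow with this property preserves a smooth volume \cite{LS,LMM}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{theorem:capacities}(iv)]
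For $p\in[0,1]$, let $a_p=p^2a^\un+(1-p)^2a^\st$. For $A,A'>0$, we have
\begin{equation}\label{eq:harmonic}
\min_{p\in[0,1]}\big(p^2A+(1-p)^2A'\big)=\frac{AA'}{A+A'}.
\end{equation}
The definition of $D$ therefore gives $h_\mu\le D\int a_p\mathrm{d}\mu$ for every ergodic $\mu$. In other words, $P(-Da_p)\le0$ for every $p$.

For $x\in K$, define $t_\pm$, $\alpha$ and $\beta$ by
\begin{equation*}
S_0^{t_+}a^\un(x)=S_{t_-}^0a^\st(x)=\ell,\qquad S_{t_-}^0a^\un(x)=\alpha\ell,\qquad S_0^{t_+}a^\st(x)=\beta\ell.
\end{equation*}
The functions $\alpha$ and $\beta$ are positive and uniformly bounded. They change by $\mathcal{O}(1/\ell)$ along orbit arcs of length $1$. Fix $\eta\in(0,1)$, and let $H=\set{x\in K:\alpha\beta\le1+\eta}$.

We first show that every orbit visits $H$. Given $x\in K$, let $U(t)=S_0^ta^\un(x)$. For a small constant $\omega>0$, let $t_*$ maximize the function
\begin{equation*}
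t\mapsto S_0^ta^\st(x)-\omega U(t)^2/\ell
\end{equation*}
on $\R$. The maximum is non-negative, so $|t_*|\le C\ell/\omega$. Evaluate $t_\pm,\alpha,\beta$ at $\phi_{t_*}x$, and let $\nu=2\omega U(t_*)/\ell$. Comparing the value at $t_*$ with the values at $t_*+t_+$ and $t_*+t_-$, we find
\begin{equation*}
\beta\le\nu+\omega\quad\textup{and}\quad\nu\alpha\le1+\omega\alpha^2.
\end{equation*}
Hence $\alpha\beta\le1+\omega(\alpha+\alpha^2)\le1+\eta/2$ if $\omega$ is small. For small $\epsilon$, it follows that $\phi_{\lfloor t_*\rfloor}x\in H$.

Next we cover $H$. For $x\in H$, \eqref{eq:harmonic} gives
\begin{equation*}
\min_pS_{t_-}^{t_+}a_p(x)=\ell\,\frac{1+\alpha+\beta+\alpha\beta}{2+\alpha+\beta}\le(1+\eta)\ell.
\end{equation*}
So $S_{t_-}^{t_+}a_p(x)\le(1+2\eta)\ell$ for some $p$ in a finite set that is independent of $x$ and $\epsilon$. Split $H$ into $\mathcal{O}(\ell^2)$ pieces according to the values of $p$, $k_-=\lceil t_-\rceil$ and $k_+=\lfloor t_+\rfloor$.

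Apply \eqref{eq:pressure} to $-Da_p$. A subset of one piece that is $\delta$-separated on $[k_-,k_+]$ has at most $C_\eta\epsilon^{-D-C\eta}$ points, with $C$ independent of $\eta$. At each of these points, $S_0^{k_+}J^\un+S_{k_-}^0J^\st=(n-1)\ell+\mathcal{O}(1)$. By Lemma \ref{lemma:covering}, its Bowen ball is covered by $C_\eta\epsilon^{-1-\eta}$ sets of diameter less than $\epsilon$. Lemma \ref{lemma:hole} now gives $\cC_q(\epsilon)\le C_\eta\ell^{3+1/q}\epsilon^{-D-C\eta}$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{theorem:capacities}(iv)]
Let $\mu$ be an ergodic measure, with entropy $h$ and exponents $\lambda_\un,\lambda_\st$, and let $\eta>0$ be small. By the Brin--Katok theorem \cite{BK} and the ergodic theorem, there is $\delta>0$ with the following property. For every large $T$, there is a set of at least $e^{T(h-\eta)}$ points of $K$, which is $\delta$-separated on $[0,T]$, and on which
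\begin{equation*}
|S_0^ta^\un-t\lambda_\un|+|S_0^ta^\st-t\lambda_\st|\le\eta T\quad\textup{for }t\in[0,T].
\end{equation*}
Let $\delta'$ be small in terms of $\delta$ and $\eta$. Shadow these points within $\delta'$ by periodic points, using Proposition \ref{proposition:closing}(ii), and apply the pigeonhole principle to the periods. We obtain a number $T'\in[T,T+L]$ and a set $Z$ with the following properties:
\begin{itemize}
\item $\#Z\ge c_\eta e^{T(h-\eta)}$, and $Z$ is $\delta/2$-separated on $[0,T]$;
\item every $y\in Z$ has a period $T_y\in[T',T'+\delta']$;
\item on every arc of length $t\le2T$ of these orbits, the integrals of $a^\un$ and $a^\st$ are at most $t\lambda_\un+C\eta T$ and $t\lambda_\st+C\eta T$, with $C$ independent of $\eta$.
\end{itemize}

Let $\ell'=(1-C'\eta)\ell$, where $C'$ is a large constant independent of $\eta$. We choose
\begin{equation*}
T=\frac{\ell'}{\lambda_\un}+\frac{\ell'}{\lambda_\st},\qquad t_-=-\frac{\ell'}{\lambda_\st},\qquad t_+=\frac{\ell'}{\lambda_\un}+L+1.
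\end{equation*}
Let $x$ lie on the orbit of a point of $Z$. By Remark \ref{remark:distortion}, $\n{D\phi_t}=o(1/\epsilon)$ on $B_{2\delta'}(x;t_-,t_+)$, uniformly for $t\in[t_-,t_+]$. Hence $B(x,2\epsilon)\subseteq B_{\delta'}(x;t_-,t_+)$ when $\epsilon$ is small.

Suppose that $\phi_ty$ and $\phi_{t'}y'$ lie in the same ball of radius $\epsilon$, where $y,y'\in Z$, $t,t'\in[0,T'+\delta']$ and $|t-t'|\le\delta'$. Then $\dist(\phi_uy,\phi_uy')\le C\delta'$ for $u\in[t+t_-,t+t_+]$. This interval is longer than $T_y$ and is contained in $[-2T',3T']$. Since $|T_y-T_{y'}|\le\delta'$, periodicity extends the estimate to all $u\in[0,T]$, with a constant that depends only on $\sup|X|$. As $\delta'$ is small in terms of $\delta$, this forces $y=y'$.

Thus, during each time interval of length $\delta'$ in $[0,T'+\delta']$, at most one point of $Z$ visits a given ball of radius $\epsilon$. By \ref{F2}, it stays there for a time $\mathcal{O}(\epsilon)$. The average over $y\in Z$ of the invariant probability measures on the orbits of $y$ therefore gives mass at most $C_\eta\epsilon/\#Z$ to the ball. We conclude that $\cC_\infty(\epsilon)\ge c_\eta e^{T(h-\eta)}$. It remains to let $\eta\to0$ and to take the supremum over $\mu$.
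\end{proof}

\appendix

\section{Lower bounds for entire functions}\label{appendix}

The first lemma transfers the growth of a function from one complex value of a parameter to most very small real values.

\begin{lemma}\label{lemma:propagation}
For $B_0,B_1\ge1$ there is $C>0$ such that the following holds for all $r,\Psi\ge C$. Let $f$ be holomorphic on $\CC^2$, with
\begin{equation*}
|f(z,t)|\le2\quad\textup{for }|z-2B_0r|\le B_0r\textup{ and }|t|\le e^r.
\end{equation*}
Assume that $|f(z_1,t_1)|\ge e^\Psi$ for some $|z_1|\le B_1r$ and $|t_1|\le1$. If $t$ is uniformly distributed in $[0,e^{-B_0r}]$, then $\max_{|z|\le Cr}|f(z,t)|\ge e^{\Psi/C}$ with probability at least $1-4/r$.
\end{lemma}

\begin{proof}
Write $f(z,t)=\sum_kb_k(t)y^k$, where $y=(z-2B_0r)/(B_0r)$. By Cauchy's inequality, $|b_k(t)|\le2$ for $|t|\le e^r$. At $z_1$ we have $|y|\le Y\coloneqq2+B_1$, so some $k$ satisfies $|b_k(t_1)|(2Y)^k\ge e^\Psi/2$. For this $k$, we have $k\ge\Psi/C$ and $|b_k(t_1)|\ge2(2Y)^{-k}$.

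Let $h(t)=b_k(e^{-B_0r}t)/2$ and $a=(B_0+1)k\log(2Y)$. Apply Hadamard's three circles theorem to $b_k/2$ with the radii $e^{-B_0r}$, $1$ and $e^r$. It gives a point $t_2$ with $|t_2|=1$ and $|h(t_2)|\ge e^{-a}$.

On the disk $\set{|t|<e^r}$ we have $|h|\le1$. Let $\mathfrak{g}\ge0$ be the Green function of this disk. By the Poisson--Jensen formula,
\begin{equation*}
-\log|h(t)|=H(t)+\sum_\omega\mathfrak{g}(t,\omega)\quad\textup{for }|t|<2,
\end{equation*}
where $\omega$ runs over the zeros of $h$ of modulus less than $2$, and $H\ge0$ is harmonic on $\set{|t|<2}$. For $|t|\le1$, Harnack's inequality gives $H(t)\le9H(t_2)\le9a$, and we have $\mathfrak{g}(t,\omega)=r-\log|t-\omega|+\mathcal{O}(1)$. In particular $\mathfrak{g}(t_2,\omega)\ge r/2$, so there are at most $2a/r$ zeros $\omega$. Hence
\begin{equation*}
-\log|h(t)|\le12a+\sum_\omega\log^+\frac{1}{|t-\omega|}\quad\textup{for }t\in[0,1].
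\end{equation*}
The integral of the last sum over $[0,1]$ is at most $4a/r$. By Markov's inequality, $|h|\ge e^{-13a}$ on $[0,1]$ outside a set of measure at most $4/r$.

Thus, with probability at least $1-4/r$, we have $|b_k(t)|\ge C_1^{-k}$, where $C_1=(2Y)^{13(B_0+1)}$. Cauchy's inequality then gives $\max_{|y|=eC_1}|f|\ge e^k$.
\end{proof}

The second lemma converts growth into zeros.

\begin{lemma}\label{lemma:zeros}
For every integer $p\ge1$ there is $C_p$ with the following property. Let $r>0$, and let $f$ be an entire function with $|f-1|\le1/2$ on $\set{\re z\ge r/2}$. Then, for $\lambda\ge4$,
\begin{equation*}
\cT_f(r)\le C_p\big(1+N_f(\lambda r)\log\lambda+\lambda^{-p}\cT_f(\lambda r)\big).
\end{equation*}
\end{lemma}

\begin{proof}
By scaling, we may assume $r=1$. On $\set{|z|<\lambda}$, the Poisson--Jensen formula reads $\log|f|=H-\sum_\omega\mathfrak{g}(\cdot,\omega)$. Here $\omega$ runs over the zeros of $f$ in this disk, and $0\le\mathfrak{g}(z,\omega)\le\log(2\lambda/|z-\omega|)$. The function $H$ is harmonic and satisfies $\log|f|\le H\le\cT_f(\lambda)$.

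Since $H(3/4)\ge-\log2$, Harnack's inequality gives $|H|\le C(1+\cT_f(\lambda))$ on $\set{|z|\le\lambda/2}$. Let $H_p$ be the Taylor polynomial of $H$ at $0$ of degree $p-1$. On the closed unit disk,
\begin{equation*}
|H-H_p|\le\mathcal{E}\coloneqq C_p\lambda^{-p}(1+\cT_f(\lambda)).
\end{equation*}
On the disk $\set{|z-3/4|\le1/4}$, we have $|\log|f||\le1$, and each $\mathfrak{g}(\cdot,\omega)$ has mean at most $C\log\lambda$. The mean of $|H_p|$ on this disk is thus at most $1+CN_f(\lambda)\log\lambda+\mathcal{E}$. All norms on the space of polynomials of degree less than $p$ in two real variables are equivalent. So the same bound, multiplied by a constant depending on $p$, holds for the supremum of $|H_p|$ on the unit disk. We conclude with $\log|f|\le H_p+\mathcal{E}$.
\end{proof}

\end{document}
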